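# Decoding Gabidulin Codes Beyond Half the Minimum Distance Is NP-Hard

Claude

*Autonomous unpublished manuscript*

## Abstract

A Gabidulin code of length $n$ and minimum rank distance $d$ can be decoded in polynomial time up to radius $\lfloor (d-1)/2\rfloor$. NP-hardness was known only at radius $d-2$, for codes of dimension one. We prove NP-completeness at radius at most $d/2+n^{\varepsilon}$, at every rate and over every fixed base field. We also prove it at every larger constant fraction of $d$ below $1$. For high-rate codes, we prove NP-completeness at exactly one error beyond the unique decoding radius, already for $d=4$. The reductions are deterministic and preserve the number of solutions.

## 1. Introduction

Fix a prime power $q$ of characteristic $p$, and let $K=\mathbb F_{q^m}$. The rank of a vector in $K^n$ is the $\mathbb F_q$-dimension of the span of its entries. For $\mathbb F_q$-independent $\gamma_1,\dots,\gamma_n\in K$, the Gabidulin code of dimension $k$ is
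$$\Big\{(f(\gamma_1),\dots,f(\gamma_n)) : f=\sum_{i<k}f_iX^{q^i},\ f_i\in K\Big\}.$$
Its minimum rank distance is $d=n-k+1$ [1].

**Dec-Gab.** Given a Gabidulin code, a word $y\in K^n$ and a radius $w$, is there a codeword within rank distance $w$ of $y$?

The problem is easy for $w<d/2$ and trivial for $w\ge d-1$. Its complexity in between was left open by Renner et al. [2], who note that several cryptosystems rely on it.

### Previous results

- Wachter-Zeh [3] and Raviv and Wachter-Zeh [4] showed that lists can be exponentially large, for some codes already at one error beyond unique decoding. This prevents writing down the whole list. It does not prevent finding one codeword, or decoding in time polynomial in the list size.
- For general $K$-linear codes, Gaborit and Zémor [5] proved that decoding is NP-hard under randomized reductions. Gandikota, Jha and Venkitesh [6] made this deterministic at every rate. These results do not cover Gabidulin codes.
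- Gaborit [7] proved in October 2026 that Dec-Gab is NP-complete for $k=1$ and $w=d-2$, the largest nontrivial radius. To my knowledge this is the best previous result.

### New results

For a Boolean circuit $\Gamma$, let $\#\Gamma$ be its number of satisfying assignments. We assume that $\Gamma$ consists of NAND gates, and that its inputs and gates number $r-1$ in total. Adding unused gates makes $r$ as large as we wish without changing $\#\Gamma$.

**Theorem A (every rate and relative radius).** *Fix rationals $0\le R<1$, $\frac12\le\rho<1$ and $\varepsilon>0$. For all large $r$ there is a Gabidulin code $\mathcal C_r$, constructible in time $\mathrm{poly}(r)$, with $k=Rn+O(1)$ and $m=O(n)$, such that the following holds. A deterministic polynomial-time algorithm maps $\Gamma$ to a word $y$ and a radius $w$ with*
$$|w-\rho d|\le n^{\varepsilon},$$
*and exactly $\#\Gamma$ codewords of $\mathcal C_r$ lie within distance $w$ of $y$.*

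*If $\rho=\frac12$, then $m\le 3n$. If also $R=0$, then $k=1$ and $m=n$.*

**Theorem B (one extra error).** *Given $\Gamma$ and an integer $d\ge4$ with $d\equiv0$ or $1\pmod 4$, one can construct, deterministically in time $\mathrm{poly}(r,d)$, a Gabidulin code of distance $d$ and length $n=O(r^4d)$, together with a word $y$, such that exactly $\#\Gamma$ codewords lie within distance*
$$\lfloor (d-1)/2\rfloor+1$$
*of $y$.*

Dec-Gab is in NP, so it is NP-complete in all these regimes. By Theorem A, at every rate $R$ the threshold for efficient worst-case decoding of Gabidulin codes is the relative radius $(1-R)/2$, unless P = NP. Reed–Solomon codes, by contrast, can be decoded up to $1-\sqrt R$ [8]. In Theorem B one may take $d=4$, or take $d$ so large that $d\ge n^{1-\varepsilon}$.

### Method

We use the first of the two mechanisms behind the decoding of low-rank parity-check codes, and one step resembles the second. The mechanisms are due to Gaborit, Murat, Ruatta and Zémor [9], and appear as the *product condition* and the *intersection condition* in Renner, Puchinger, Wachter-Zeh, Hollanti and Freij-Hollanti [10, Lemma 4 and Theorem 5].

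1. When a product of subspaces has the largest possible dimension, one equation over the extension unfolds into many equations over the base. In [10] the unfolded system is linear and gives a decoder. Here it is quadratic and encodes a circuit (Lemmas 2, 8 and 9).
2. An error support can be located by intersecting shifted copies of a known space. In [10] the shifts are multiplicative. An intersection of Galois shifts appears in our proof that raising the rate creates no new solutions (Lemma 5).

We work near words that have exponentially many codewords at distance $d/2$, obtained from a large subfield as in [4]. Independent monomials are also used to encode quadratic systems in [7].

## 2. Preliminaries

In fixed characteristic, finite fields, embeddings between them, and normal bases can be computed in deterministic polynomial time [11, 12]. Dimensions and tensor products are over $\mathbb F_q$ unless stated otherwise. A *$q$-polynomial* of *$q$-degree* at most $D$ is a polynomial $\sum_{i\le D}a_iX^{q^i}$.

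We use three standard facts [1].

- **(G1)** If $x_1,\dots,x_w\in K$ are $\mathbb F_q$-independent, then $(x_l^{q^j})_{1\le l,j\le w}$ is invertible.
- **(G2)** For a $w$-dimensional subspace $E\subseteq K$, the polynomial $\Lambda_E=\prod_{x\in E}(X-x)$ has the form $\sum_{i=0}^w\lambda_iX^{q^i}$, with $\lambda_w=1$ and $\lambda_0\ne0$.
- **(G3)** Let $U\subseteq K$ have basis $h_1,\dots,h_n$, and let $2\le d\le n$. Then
$$\mathcal C(U,d)=\Big\{e\in K^n:\sum_ie_ih_i^{q^j}=0\text{ for }1\le j\le d-1\Big\}$$
is a Gabidulin code of distance $d$. Its evaluation points can be found by linear algebra.

Identify $e\in K^n$ with $\sum_i e_i\otimes h_i\in K\otimes U$. Its rank $w$ is its tensor rank, which does not change when $K$ or $U$ is enlarged. Write $e=\sum_{l=1}^wa_l\otimes x_l$ and put
$$\operatorname{Loc}(e)=\langle x_1,\dots,x_w\rangle,\qquad S_j(e)=\sum_la_lx_l^{q^j}.$$
Both depend only on $e$. The *syndrome* of $e$ is $S(e)=(S_1(e),\dots,S_{d-1}(e))$. By (G1), a tensor with zero syndrome and rank less than $d$ is zero.

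If $\Lambda_{\operatorname{Loc}(e)}=\sum_i\lambda_iX^{q^i}$, then for every $j\ge0$,
$$\sum_i\lambda_i^{q^j}S_{i+j}(e)=\sum_la_l\,\Lambda_{\operatorname{Loc}(e)}(x_l)^{q^j}=0.\tag{1}$$

Given $s\in K^{d-1}$, we can compute a word $y$ with syndrome $s$. The codewords within distance $w$ of $y$ correspond bijectively to the tensors in $K\otimes U$ with syndrome $s$ and rank at most $w$. It therefore suffices to construct $U$ and $s$.

Both reductions start from the following standard encoding.

**Lemma 1.** *For any finite field $F$, one can compute an $F$-space $\mathcal Z_F$ of symmetric $r\times r$ matrices that contains exactly $\#\Gamma$ matrices of rank one, up to scalars.*

*Proof.* Index rows and columns by $0,\dots,r-1$, where the positive indices name the inputs and gates. Impose:

- $Z_{ii}=Z_{0i}$ for all $i$;
- $Z_{0l}=Z_{00}-Z_{ij}$ for each gate $l=\mathrm{NAND}(i,j)$;
- $Z_{0o}=Z_{00}$ for the output $o$.

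A symmetric matrix of rank one is a multiple of $vv^{\mathsf T}$ for some $v\neq0$. The equations $v_i^2=v_0v_i$ force $v_0\ne0$. After scaling to $v_0=1$, the conditions say exactly that $v$ is Boolean and lists the values in an accepting computation. ∎

## 3. A full-length code near half its distance

Let $g\ge108r^5$ and $Q=q^g$. Write $F=\mathbb F_Q=\mathbb F_q(\theta)$ and $K=\mathbb F_{Q^2}=F\oplus\beta F$. A *line* is a one-dimensional $F$-subspace of $K$.

**Lemma 2.** *One can compute an $\mathbb F_q$-subspace $V\subseteq K$ of dimension $c\le3r^2$ such that exactly $\#\Gamma$ lines meet $V$ in dimension $3$, and every other line meets $V$ in dimension at most $1$.*

*Proof.* For $0\le j<3r$, put $t_j=j+6rj^2$ and $\eta_j=\theta^{r^2t_j}$. This is the usual quadratic Sidon set: $t_j+t_{j'}$ determines $j+j'$ and $j^2+j'^2$, and hence $\{j,j'\}$. Also $t_j<54r^3$. Thus the products
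$$\theta^{i+ri'}\eta_j\eta_{j'}\qquad(0\le i,i'<r,\ \ 0\le j\le j'<3r)\tag{2}$$
are powers of $\theta$ with distinct exponents below $g$. They are therefore $\mathbb F_q$-independent.

Let $\mathcal M$ be the space of $r\times3r$ matrices $M=[Z_1\,|\,Z_2\,|\,Z_3]$ with $Z_1,Z_2,Z_3\in\mathcal Z_{\mathbb F_q}$. Regard row $i$ of $M$ as the linear form $\ell_i=\sum_jM_{ij}Y_j$. Define
$$a(M)=\sum_i\theta^i\ell_i(\eta),\qquad b(M)=\sum_i\theta^{ri}\ell_i(\eta),\qquad \psi(M)=a(M)+\beta\, b(M).$$
The map $\psi$ is linear, and it is injective by the independence of (2). Let $V=\psi(\mathcal M)$.

Take independent $M,M'\in\mathcal M$, with row forms $\ell_i$ and $\ell_i'$, and suppose that $\psi(M)$ and $\psi(M')$ lie on one line. Then
$$0=a(M)b(M')-a(M')b(M)=\sum_{i,i'}\theta^{i+ri'}\,(\ell_i\ell'_{i'}-\ell'_i\ell_{i'})(\eta).$$
By the independence of (2), we get $\ell_i\ell'_{i'}=\ell'_i\ell_{i'}$ as polynomials, for all $i,i'$.

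Choose $i$ with $\ell_i\ne0$. The form $\ell_i'$ is not a scalar multiple of $\ell_i$, since otherwise $M'$ would be the same multiple of $M$. By unique factorization, $\ell_i$ divides every $\ell_{i'}$. Hence $\ell_{i'}=v_{i'}\ell_i$ and $\ell'_{i'}=v_{i'}\ell'_i$ for a nonzero vector $v\in\mathbb F_q^r$.

So $M$ and $M'$ both have column space $\mathbb F_qv$. Their blocks are symmetric, and are therefore multiples of $vv^{\mathsf T}$. In particular, $vv^{\mathsf T}\in\mathcal Z_{\mathbb F_q}$.

Since $M$ determines $v$ up to a scalar, the whole intersection of the line with $V$ is contained in
$$V_v=\{\psi([\mu_1vv^{\mathsf T}\,|\,\mu_2vv^{\mathsf T}\,|\,\mu_3vv^{\mathsf T}]):\mu_1,\mu_2,\mu_3\in\mathbb F_q\}.$$

Conversely, let $0\neq vv^{\mathsf T}\in\mathcal Z_{\mathbb F_q}$. Then $V_v$ has dimension $3$ and lies on the line spanned by $\sum_iv_i\theta^i+\beta\sum_iv_i\theta^{ri}$. By the above, it is the whole intersection of that line with $V$. Nonproportional vectors $v$ give different spaces $V_v$, so Lemma 1 gives the count. ∎

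Let $\sigma\in\{0,1\}^{2g-1}$ be the syndrome with $\sigma_g=1$ and all other entries zero.

**Proposition 3.** *One can compute $P\in K\otimes K$ of rank $c$ such that exactly $\#\Gamma$ tensors in $K\otimes K$ have syndrome $\sigma+S(P)$ and rank at most $g+c-3$.*

*Proof.* Identify $a\otimes x$ with the map $z\mapsto a\operatorname{Tr}_{K/\mathbb F_q}(xz)$. This identifies $K\otimes K$ with the $\mathbb F_q$-linear maps on $K$ and preserves rank. The tensor $e$ becomes $z\mapsto\sum_{j=0}^{2g-1}S_j(e)z^{q^j}$. Thus the tensors with syndrome $\sigma$ are exactly the maps
$$z\mapsto\lambda z+z^Q\qquad(\lambda\in K).$$
These maps are nonzero and $F$-linear, so each has rank $g$ or $2g$.

An $F$-linear map whose image is the line $L=uF$ has the form
$$z\mapsto u\operatorname{Tr}_{K/F}(u'z)=uu'z+uu'^Qz^Q$$
for a unique $u'\ne0$. It has syndrome $\sigma$ exactly when $uu'^Q=1$. So each line $L$ is the image of exactly one tensor $e_L$ with syndrome $\sigma$. Moreover, $\operatorname{Loc}(e_L)=u'F$ is a line.

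Choose a $c$-dimensional subspace $B_0\subseteq F$, and let $B=\{b+\beta b^q:b\in B_0\}$. Every line meets $B$ in dimension at most $1$. Indeed, $b'=\mu b$ and $b'^q=\mu b^q$ with $b\ne0$ imply $\mu^q=\mu$.

Take bases $(v_i)$ of $V$ and $(b_i)$ of $B$, and put $P=\sum_{i=1}^cv_i\otimes b_i$. The tensors with syndrome $\sigma+S(P)$ are the sums $e+P$ with $S(e)=\sigma$.

If $e$ has rank $2g$, then $\operatorname{rk}(e+P)\ge2g-c>g+c-3$.

Otherwise $e=e_L$ for some $L$. Concatenating minimal decompositions writes $e_L+P$ as a sum of $g+c$ simple tensors. Their left factors span $L+V$. Their right factors span $\operatorname{Loc}(e_L)+B$, which has dimension at least $g+c-1$. Sylvester's rank inequality gives
$$g+c-\dim(L\cap V)-1\ \le\ \operatorname{rk}(e_L+P)\ \le\ g+c-\dim(L\cap V).$$
The rank is thus at most $g+c-3$ if $\dim(L\cap V)=3$, and at least $g+c-2$ if $\dim(L\cap V)\le1$. Lemma 2 finishes the proof. ∎

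The code here is $\mathcal C(K,2g)$, with $m=n=d=2g$ and $k=1$. The excess $c-3$ over $d/2$ does not depend on $g$.

## 4. Raising the rate

We now enlarge $U$ and keep $d=2g$. To control the solutions, we show that a space defined by equations of small $q$-degree projects to each coordinate with either very small or very large image.

**Lemma 4.** *Let $\delta\ge1$ and $C=N2^{N^2}$. Let $A$ be an $N\times N$ matrix of $q$-polynomials over $F=\mathbb F_{q^g}$, of $q$-degree at most $\delta$, and let $E\subseteq F^N$ be its kernel. For each coordinate projection $\pi_j$, either $\dim\pi_j(E)\le C\delta$ or $\dim\pi_j(E)\ge g-C\delta$.*

*Proof.* The $q$-polynomials form a ring under composition. In this proof, degree means $q$-degree. Frobenius is bijective on $F$, so we can divide with remainder in the form $a=b\circ u+v$.

For $a,b$ of degree at most $D_0$, Euclid's algorithm gives an invertible $2\times2$ matrix $G_0$ with $(a,b)G_0=(*,0)$. The degrees of the quotients sum to at most $D_0$, so the entries of $G_0$ have degree at most $D_0$.

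Process the rows of $A$ in order. In each row, combine pairs of columns that are not yet pivot columns until at most one of them has a nonzero entry in that row. Make that column, if there is one, the next pivot column.

After at most $N^2$ such steps and some column swaps, we obtain an invertible matrix $G$ with $AG=[A'\,|\,0]$. Here $A'$ has $s$ columns, and its pivot rows form a triangular matrix with nonzero diagonal.

After $l$ steps, the current matrix has degree at most $2^l\delta$, and the accumulated transformation has degree at most $(2^l-1)\delta$. So all entries of $A'$ and $G$ have degree at most $D=2^{N^2}\delta$.

A nonzero $q$-polynomial of degree at most $D$ has at most $q^D$ roots. Triangularity therefore gives $\dim\ker A'\le ND=C\delta$. Also
$$E=G(\ker A'\times F^{N-s}).$$

If row $j$ of $G$ vanishes in the last $N-s$ columns, then $\dim\pi_j(E)\le C\delta$. Otherwise $\pi_j(E)$ contains the image of $F$ under a nonzero $q$-polynomial of degree at most $D$. That image has dimension at least $g-D$. ∎

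**Lemma 5.** *Let $N\ge4$ be even, $C=N2^{N^2}$, $\delta\ge1$ and $g>(NC+2)\delta$. Let $K'=\mathbb F_{Q^N}\supset K$. For every $n$ with*
$$2g\le n\le2g+(N-4)(g-C\delta-1),$$
*one can compute an $n$-dimensional space $U$, with $K\subseteq U\subseteq K'$, such that every $e\in K'\otimes U$ with syndrome $\sigma$ and rank at most $g+\delta$ lies in $K\otimes K$.*

*Proof.* Let $\varphi$ generate $\operatorname{Gal}(K'/K)$. Write $z\in K'$ in a normal basis as $z=\sum_{i<N/2}\zeta_i\varphi^i(\nu)$, with $\zeta_i\in K$. Then $\varphi$ shifts the $\zeta_i$ cyclically, and $z\in K$ exactly when all the $\zeta_i$ are equal.

Expand $\zeta_0,\ \zeta_1-\zeta_0,\ \zeta_2-\zeta_0,\dots$ in the basis $1,\beta$. This gives $F$-linear coordinates $z_1,\dots,z_N$ on $K'$, in which $K=\{z_3=\dots=z_N=0\}$.

Choose subspaces $W_5,\dots,W_N\subseteq F$, each of dimension less than $g-C\delta$, whose dimensions sum to $n-2g$. Put
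$$U=\{z: z_3=z_4=0,\ \ z_j\in W_j\text{ for }j\ge5\}.$$
We have $K\subseteq U$, and every element of $U$ satisfies $\zeta_0=\zeta_1$. Hence
$$\bigcap_i\varphi^i(U)=K.\tag{3}$$

Let $e$ be as in the statement. Put $E=\operatorname{Loc}(e)\subseteq U$ and $\Lambda_E=\sum_i\lambda_iX^{q^i}$.

*Step 1: $E$ is defined by equations of small $q$-degree.* If $\dim E<g$, then (1) with $j=g$ gives $\lambda_0=0$, contrary to (G2). So $\dim E\ge g$.

For $1\le j\le g-\delta-1$, all syndrome indices in (1) lie between $1$ and $2g-1$, and (1) gives $\lambda_{g-j}=0$. Therefore
$$\Lambda_E(z)=\sum_{i=0}^{\delta}\Big(\lambda_iz^{q^i}+\lambda_{g+i}(z^Q)^{q^i}\Big).$$
The map $z\mapsto z^Q$ is $F$-linear. In our coordinates, $\Lambda_E$ is thus an $N\times N$ matrix of $q$-polynomials over $F$ of $q$-degree at most $\delta$, and its kernel is $E$.

*Step 2: most of $E$ lies in $K$.* For $j\ge3$, the definition of $U$ gives $\dim\pi_j(E)<g-C\delta$. Lemma 4 then gives $\dim\pi_j(E)\le C\delta$. Hence
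$$\dim(E\cap K)\ge g-NC\delta>2\delta.$$

*Step 3: descent.* Let $e'=(\varphi\otimes\varphi)(e)$. Its syndrome is $\varphi(\sigma)=\sigma$. Since $E\cap K\subseteq E\cap\varphi(E)$,
$$\operatorname{rk}(e-e')\le\dim(E+\varphi(E))\le2(g+\delta)-\dim(E\cap K)<2g.$$
The syndrome of $e-e'$ is zero, so $e=e'$. Thus $\varphi(E)=E$, and (3) gives $E\subseteq K$.

Finally, write $e=\sum_l a_l\otimes x_l$ with independent $x_l\in K$. The equality $e=e'$ gives $\varphi(a_l)=a_l$, so every $a_l$ lies in $K$. ∎

## 5. Raising the radius, and the proof of Theorem A

**Lemma 6.** *Consider a Dec-Gab instance with parameters $(m,n,k,d,w)$. Let $t\ge0$ satisfy $n+t\le m$ and $w+t<d$. One can construct an instance with parameters $(2m,n+t,k,d+t,w+t)$ and the same number of solutions. The new code depends only on the old code and $t$.*

*Proof.* Let $K$ be the field of the instance and $K(\beta)$ a quadratic extension. Extend the evaluation points to independent elements $\gamma_1,\dots,\gamma_{n+t}$ of $K$. Take the code over $K(\beta)$ on these points, and the word
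$$y'=(y,\ \beta\gamma_{n+1},\dots,\beta\gamma_{n+t}).$$
Write a message as $f+\beta f'$, where $f$ and $f'$ have coefficients in $K$.

Suppose $f'\ne0$. The $\beta$-components of the first $n$ error entries form a nonzero codeword of the old code. So the error has rank at least $d>w+t$.

Suppose $f'=0$. The first $n$ error entries form the old error of $f$ and lie in $K$. The last $t$ entries are independent modulo $K$. So the rank is the old rank plus $t$. ∎

**Proof of Theorem A.** Fix an integer $a\ge6$ with $a\varepsilon>2$. Put
$$g=r^a,\qquad \delta=6r^2,\qquad T=\Big\lfloor\frac{2\rho-1}{1-\rho}\,g\Big\rfloor,\qquad d=2g+T,$$
$$k=\max\Big(1,\Big\lfloor\frac{Rd}{1-R}\Big\rfloor\Big),\qquad n=k+d-1.$$
Then $k=Rn+O(1)$, and $k/g$ tends to $\kappa=R/((1-R)(1-\rho))$ as $r\to\infty$.

Start with the instance of Proposition 3. It has radius $w_0=g+c-3$ and exactly $\#\Gamma$ solutions.

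If $R>0$, let $N$ be the least even integer greater than $4+\kappa$. For large $r$, Lemma 5 gives a space $U$ of dimension $2g+k-1$. Pass to the code $\mathcal C(U,2g)$ over $K'$, which has dimension $k$, and keep the same syndrome and radius.

Every old solution is still a solution. Conversely, if $e$ is any solution, then $e-P$ has syndrome $\sigma$ and rank at most $g+2c\le g+\delta$. By Lemma 5, $e\in K\otimes K$. So the solution set is unchanged.

If $\rho>\frac12$, apply Lemma 6 once with $t=0$. Then apply it a bounded number of times, with values $t\le g/2$ that sum to $T$. The hypotheses hold at every step, for two reasons:

- The distance minus the radius remains $g-c+3>g/2$.
- After each application the length is at most half the extension degree, and the next $t$ is smaller than the length.

The final code has parameters $n,k,d$ and $m=O(g)=O(n)$. It depends only on $r$. The final radius $w=g+T+c-3$ satisfies
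$$|w-\rho d|\le3r^2+4\le n^\varepsilon$$
for large $r$.

If $\rho=\frac12$ and $R>0$, then $m/n$ tends to $N/(2+\kappa)\le(6+\kappa)/(2+\kappa)<3$. If $\rho=\frac12$ and $R=0$, the code is that of Proposition 3. ∎

## 6. Exactly one error beyond unique decoding

In this section $g\ge1$ is arbitrary, $Q=q^g$, $F=\mathbb F_Q$ and $d=4g$. A *plane* is a two-dimensional $F$-space. We use the alternating $F$-bilinear map
$$\Delta(x,y)=xy^Q-x^Qy=x\prod_{\mu\in F}(y-\mu x),\tag{4}$$
both on field elements and on polynomials. For a plane $E$ with basis $x,y$, the class $\Delta(E)=F^*\Delta(x,y)$ does not depend on the basis.

**Lemma 7.** *Let $K\supseteq F$ be a finite field, $U\subseteq K$ a subspace, and $\Omega\in K^*$. Define $s\in K^{4g-1}$ by $s_g=1$, $s_{3g}=-\Omega^{Q(Q-1)}$, and $s_j=0$ otherwise. The tensors in $K\otimes U$ with syndrome $s$ and rank at most $2g$ correspond bijectively to the planes $E\subseteq U$ with $\Delta(E)=F^*\Omega$.*

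*Proof.* Let $E$ be a plane with basis $x,y$. Expanding the determinant with rows $(x^{Q^i},y^{Q^i},X^{Q^i})$, $i=0,1,2$, gives
$$\Lambda_E=X^{Q^2}+\lambda_gX^Q+\Delta(x,y)^{Q-1}X\tag{5}$$
for some $\lambda_g\in K$.

Let $e$ have syndrome $s$ and rank at most $2g$. Write $\Lambda_{\operatorname{Loc}(e)}=\sum_i\lambda_iX^{q^i}$, with $\lambda_i=0$ for indices out of range. Equation (1) gives
$$\lambda_{g-j}^{q^j}\,s_g+\lambda_{3g-j}^{q^j}\,s_{3g}=0\qquad(1\le j\le2g-1).\tag{6}$$
The equations with $j\ne g$ say that $\lambda_i=0$ for $i\notin\{0,g,2g\}$. The equation with $j=g$ says that $\lambda_0=\lambda_{2g}\Omega^{Q-1}$.

Since $\lambda_0\ne0$, we get $\lambda_{2g}\neq0$, and so $\lambda_{2g}=1$. The polynomial is $F$-linear of degree $Q^2$, so $\operatorname{Loc}(e)$ is a plane. By (5), its class is $F^*\Omega$.

Conversely, let $E\subseteq U$ be a plane with $\Delta(E)=F^*\Omega$. By (G1), exactly one $e\in K\otimes E$ has $S_j(e)=s_j$ for $1\le j\le2g$. By (5), the coefficients of $\Lambda_E$ satisfy (6). Thus both $(s_j)$ and $(S_j(e))$ obey the monic recurrence (1) given by $\Lambda_E$, for $1\le j\le2g-1$. They therefore agree up to index $4g-1$. ∎

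We encode the circuit in an inversion problem, and then realize inversion by such planes.

**Lemma 8.** *Let $h=12r^2$ and $K_0=\mathbb F_{Q^h}$. One can compute $F$-subspaces $U_1,U_2\subseteq K_0$ such that, up to multiplication by $F^*$, exactly $\#\Gamma$ nonzero elements $u\in U_1$ satisfy $u^{-1}\in U_2$.*

*Proof.* Let $K_1=F(\theta)$ have degree $4r^2$ over $F$, and write $K_0=K_1(\xi)$. Factor the cubic minimal polynomial of $\xi$ over $K_1$ as $(X-\xi)(X^2+p_1X+p_2)$. The elements $p_1,p_2$ are monic polynomials in $\xi$ of degrees $1$ and $2$. So $1,p_1,p_2$ is a $K_1$-basis of $K_0$.

Put $U_2=K_1+K_1\xi$. For every nonzero $(x,y)\in K_1^2$,
$$(x-y\xi)(x^2+xy\,p_1+y^2p_2)\in K_1^*.$$
The nonzero solutions of $ac=b^2$ in $K_1^3$ are exactly the nonzero multiples of the triples $(x^2,xy,y^2)$. Hence a nonzero element $a+bp_1+cp_2$ has its inverse in $U_2$ exactly when $ac=b^2$.

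For $Z\in\mathcal Z_F$, write $Z(X,Y)=\sum_{i,j}Z_{ij}X^iY^j$. Put $\theta'=\theta^{2r}$. The products $\theta^i\theta'^j$ with $0\le i,j\le2r-2$ are $F$-independent. So the $F$-linear map
$$Z\mapsto u_Z=Z(\theta,\theta)+Z(\theta,\theta')\,p_1+Z(\theta',\theta')\,p_2$$
is injective. Let $U_1$ be its image.

By the same independence, for $Z\ne0$ we have $u_Z^{-1}\in U_2$ exactly when
$$Z(X,X)\,Z(Y,Y)=Z(X,Y)^2\quad\text{in }F[X,Y].$$
If this identity holds, every irreducible factor of $Z(X,Y)$ involves only one variable. Then $Z(X,Y)=A(X)B(Y)$, so $Z$ has rank one. Conversely, every multiple of $vv^{\mathsf T}$ satisfies the identity. Lemma 1 gives the count. ∎

The next lemma provides an element whose conjugates satisfy the product condition.

**Lemma 9.** *Let $|K_0|=p^H$. In time $\mathrm{poly}(H)$ one can construct an extension $K$ of $K_0$ and an element $\omega\in K$ such that evaluation at $\omega$ is injective on the $K_0$-span of the monomials*
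$$1,\qquad X^{p^i},\qquad X^{p^i+p^j}\qquad(0\le i,j\le H).$$

*Proof.* Choose distinct primes $l_1,l_2>H+2$ of size $O(H)$. Let $\alpha$ and $\beta$ generate normal bases of $\mathbb F_{p^{l_1}}$ and $\mathbb F_{p^{l_2}}$ over $\mathbb F_p$. The degrees $H,l_1,l_2$ are pairwise coprime, so
$$K=K_0\otimes_{\mathbb F_p}\mathbb F_{p^{l_1}}\otimes_{\mathbb F_p}\mathbb F_{p^{l_2}}$$
is a field. Put $\omega=\alpha+\beta$, $\alpha_i=\alpha^{p^i}$ and $\beta_i=\beta^{p^i}$.

The element $1$ is a nonzero multiple of the sum of all $l_1$ conjugates of $\alpha$. Hence $1,\alpha_0,\dots,\alpha_{H+1}$ are $\mathbb F_p$-independent, and the same holds for $\beta$. It follows that:

- the elements $1,\alpha_i,\beta_i$ with $0\le i\le H+1$ are $K_0$-independent;
- the products $\alpha_i\beta_j$ with $0\le i,j\le H$ are $K_0$-independent modulo $K_0(\alpha)+K_0(\beta)$.

Suppose that a polynomial in the given span vanishes at $\omega$. Modulo $K_0(\alpha)+K_0(\beta)$ we have
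$$\omega^{p^i}\equiv0,\qquad\omega^{p^i+p^j}\equiv\alpha_i\beta_j+\alpha_j\beta_i.$$
So the coefficient of $X^{p^i+p^j}$ is zero for $i<j$, and also for $i=j$ when $p$ is odd. When $p=2$, the monomial $X^{2^i+2^i}$ equals $X^{2^{i+1}}$.

What remains is a relation among $1$ and the elements $\alpha_i+\beta_i$ with $i\le H+1$. Such a relation is trivial. ∎

**Proof of Theorem B.** First let $d=4g$. Take $h,K_0,U_1,U_2$ from Lemma 8, and take $K,\omega$ from Lemma 9, where $p^H=Q^h$. Write $U_2^Q=\{z^Q:z\in U_2\}$, and define the $F$-space
$$\mathcal U=\Big\{u+\sum_{j=0}^{h-1}y_jX^{Q^j}\ :\ u\in U_1,\ \ y_0\in U_2^Q,\ \ y_1,\dots,y_{h-1}\in K_0\Big\}.$$
Put
$$U=\{f(\omega):f\in\mathcal U\},\qquad\Omega=\omega^{Q^h}-\omega.$$

The span in Lemma 9 contains $\mathcal U$, the polynomial $X^{Q^h}-X$, and every $\Delta(f,f')$ with $f,f'\in\mathcal U$. In particular, $\Omega\ne0$ and $U\cong\mathcal U$. The length $n=\dim U$ lies between $gh(h-1)$ and $gh(h+1)$, so $4g\le n=O(r^4d)$.

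We use the code $\mathcal C(U,4g)$, the syndrome of Lemma 7, and the radius $2g=\lfloor(d-1)/2\rfloor+1$. By Lemmas 7 and 9, the solutions correspond bijectively to the planes $E\subseteq\mathcal U$ with
$$\Delta(E)=F^*\,(X^{Q^h}-X).\tag{7}$$
It remains to match these planes with the classes counted in Lemma 8.

*From an element to a plane.* Let $u\in U_1$ be nonzero, with $u^{-1}\in U_2$. Put
$$z=\sum_{j=0}^{h-1}(u^{-Q-1}X)^{Q^j}.$$
The coefficient of $X$ in $uz$ is $u^{-Q}\in U_2^Q$, so $uz\in\mathcal U$. Since $u^{Q^h}=u$, telescoping gives
$$\Delta(u,uz)=u^{Q+1}(z^Q-z)=X^{Q^h}-X.$$
So $\langle u,uz\rangle_F$ satisfies (7).

This is the only such plane containing $u$. Indeed, by (4), the equality $\Delta(u,f')=\Delta(u,uz)$ implies $f'-uz\in Fu$. The constant polynomials in this plane form exactly $Fu$, so different classes give different planes.

*From a plane to an element.* Let $E$ satisfy (7). Choose a nonzero $f\in E$ of least ordinary degree. Complete it to a basis $f,f'$ with $\Delta(f,f')=X^{Q^h}-X$.

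By minimality, every $f'-\mu f$ with $\mu\in F$ has the same degree as $f'$. So (4) gives
$$\deg f+Q\deg f'=Q^h.$$
Since $\deg f\le\deg f'$, the polynomial $f'$ is not constant. Hence $\deg f'=Q^j$ for some $j$, and
$$Q^{j+1}\le Q^h\le Q^{j+1}+Q^j<Q^{j+2}.$$
This forces $h=j+1$ and $\deg f=0$. Thus $f=u$ is a nonzero element of $U_1$.

Let $y_0$ be the coefficient of $X$ in $f'$. Comparing coefficients of $X$ in
$$uf'^Q-u^Qf'=X^{Q^h}-X$$
gives $y_0=u^{-Q}$. Since $y_0\in U_2^Q$, we have $u^{-1}\in U_2$.

By Lemma 8, there are exactly $\#\Gamma$ solutions. This proves the theorem for $d=4g$.

For $d=4g+1$, apply Lemma 6 to this instance with $t=0$ and then with $t=1$. This is allowed because $2g+1<4g$. The new radius is $2g+1=\lfloor(d-1)/2\rfloor+1$. ∎

## 7. Consequences and scope

**Corollary 10.** *In the regimes of Theorems A and B:*

1. *No list decoder runs in time polynomial in the input length and the list size, unless P = NP.*
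2. *Even under the promise that the ball contains at most one codeword, Dec-Gab has no polynomial-time algorithm, unless NP = RP.*
3. *Computing the list size is #P-complete.*

*Moreover, Dec-Gab for the fixed codes $\mathcal C_r$ of Theorem A has no polynomial-size circuits, unless NP ⊆ P/poly.*

*Proof.* For (1), running such a decoder for the time allowed on an empty list decides whether $\#\Gamma=0$. Statements (2) and (3) hold because the reductions preserve the number of solutions; (2) also uses the Valiant–Vazirani theorem [13]. The last statement holds because $\mathcal C_r$ depends only on $r$. ∎

**Corollary 11.** *Rank syndrome decoding for $K$-linear codes is NP-complete with three parity checks and error rank two. Neither number can be lowered, unless P = NP.*

*Proof.* Hardness is Theorem B with $d=4$.

Let $H$ be any parity-check matrix and $s\ne0$. An error of rank one exists exactly when the $\mathbb F_q$-linear system $Hv=bs$, in the unknowns $v\in\mathbb F_q^n$ and $b\in K$, has a solution with $b\ne0$. This can be tested in polynomial time.

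With at most two checks, every attainable syndrome comes from an error with at most two nonzero entries. So only the radii $w\le1$ are nontrivial. ∎

**Scope.** These are worst-case results for the evaluation points constructed here. They make no claim about random Gabidulin codes or about the distributions used in cryptography. Three finer cases are not settled here:

- an excess of $n^{o(1)}$ over $d/2$ at a fixed rate $R<1$;
- full length $m=n$ at positive rate;
- Theorem B for $d\equiv2,3\pmod4$.
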